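# Non-Moufang compact connected generalized hexagons

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct compact connected generalized hexagons that are not Moufang. Every positive density on the plane that is integrably close to 1 gives a compact connected hexagon, and two of these hexagons are isomorphic exactly when the densities are affinely equivalent. The density 1 gives the $G_2$ geometry of the rolling ball. Every other density gives a non-Moufang hexagon.

## 1. Introduction

A *generalized $n$-gon* is a bipartite graph of diameter $n$ and girth $2n$ in which every vertex has at least three neighbours. The two classes of vertices are called *points* and *lines*. We write $\delta$ for graph distance. Isomorphisms are required to map points to points.

The polygon is *compact connected* if its point set and line set carry compact connected Hausdorff topologies in which the shortest path between vertices at distance $n-1$ depends continuously on its ends. It is *Moufang* if, for each path $(v_0,\dots,v_n)$, the automorphisms fixing all neighbours of $v_1,\dots,v_{n-1}$ act transitively on the neighbours of $v_0$ other than $v_1$. See [7, 13] for background.

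### Previous results

Knarr [6] and Kramer [7] proved that a finite-dimensional compact connected $n$-gon with $n\ge3$ has $n\in\{3,4,6\}$. Non-Moufang examples with $n=3$ go back to Hilbert and Moulton [8]. Examples with $n=4$ come from the work of Ferus–Karcher–Münzner [3] and Thorbergsson [11].

For $n=6$, the known examples are Tits' split Cayley hexagons [12] over $\mathbb R$ and $\mathbb C$, and their duals. All are Moufang. Kramer records in the introduction of [7] that no non-Moufang example was known, and to my knowledge none has been found since. The available theorems give rigidity: a compact connected hexagon is Moufang if its group of continuous automorphisms is transitive on flags [4], or just on points [7]. Free and model-theoretic constructions such as [10] give non-Moufang hexagons, but supply no compact connected topology.

### The new result

Call a measurable function $\rho:\mathbb R^2\to(0,\infty)$ *admissible* if
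$$\int_{\mathbb R^2}(1+|x|)\,|\rho(x)-1|\,dx<\infty .$$
We identify functions that agree almost everywhere. Section 2 attaches an explicit graph $\Gamma_\rho$ to each admissible $\rho$.

**Theorem.** *Let $\rho$ and $\rho'$ be admissible.*

1. *$\Gamma_\rho$ is a compact connected generalized hexagon. The points on any line form a circle, and so do the lines through any point.*
2. *$\Gamma_1$ is the real split Cayley hexagon. If $\rho\ne1$, then $\Gamma_\rho$ is not Moufang.*
3. *$\Gamma_\rho$ and $\Gamma_{\rho'}$ are isomorphic as abstract hexagons if and only if $\rho'\circ g=\rho$ for an invertible affine map $g$.*
4. *If $\rho\neq1$, there is an exact sequence*
$$0\to\mathbb R^3\to\operatorname{Aut}\Gamma_\rho\to\operatorname{Sym}(\rho)\to1,$$
*where the group $\operatorname{Sym}(\rho)$ of affine symmetries of $\rho$ is conjugate to a subgroup of $O(2)$.*

For example, the densities $1+te^{-|x|^2}$ with $t>0$ give pairwise non-isomorphic non-Moufang compact connected hexagons.

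### Method and credits

Baez and Huerta [2], building on work of Tits and of Agrachev [1], describe the real split Cayley hexagon in two ways. Its lines are the trajectories of a spinorial ball rolling along the lines of a projective plane. Its points are also the null lines in the imaginary split octonions, and two points are one roll apart when their cross product vanishes.

We use both descriptions. We keep the straight lines of a plane and change the rule for lifting them. We then use the octonionic quadric and its cross product to compactify the result. The quadric is cut along a hyperplane and reglued with a twist, in the spirit of Moulton's plane.

Our lifting rule records mass and first moment. For $\rho=1$, it is the model of the flat $(2,3,5)$-distribution known from the generalized Dido problem [9]. Deducing continuity of the geometric operations from closedness of incidence is a standard device [5].

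## 2. The construction

For $p,q\in\mathbb R^2$, let $[p,q]=\det(p,q)$. Put $E=\mathbb R\oplus\mathbb R^2$, and call the first coordinate of a vector in $E$ its *mass*. For $x\in\mathbb R^2$, put $\hat x=(1,x)$. An affine function $\lambda$ on the plane extends to a linear functional on $E$ by $\lambda(\hat x)=\lambda(x)$.

An affine line $\ell$ with direction vector $d$ determines a flag in $E$:
$$E_1(\ell)=0,\qquad E_2(\ell)=\mathbb R(0,d),\qquad E_3(\ell)=\operatorname{span}\{\hat x:x\in\ell\},\qquad E_4(\ell)=E.$$

For a closed polygon $(p_1,\dots,p_n)$ with winding number function $W$, set
$$M(p_1,\dots,p_n)=\int W(x)\,\hat x\,\rho(x)\,dx,\qquad T(p,q)=M(0,p,q).$$
Winding numbers are additive, so with cyclic indices
$$M(p_1,\dots,p_n)=\sum_i T(p_i,p_{i+1}).$$
The map $T$ is continuous and antisymmetric. For collinear $p,q,r$, it satisfies $T(p,q)+T(q,r)=T(p,r)$.

A *lift* of $\ell$ is the graph $L\subset\mathbb R^2\times E$ of a function $f:\ell\to E$ satisfying
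$$f(q)-f(p)=T(p,q)\qquad(p,q\in\ell).$$
Each $(p,e)$ with $p\in\ell$ lies on exactly one lift of $\ell$. The group $E$ acts simply transitively on these lifts by translation.

**Definition.** The vertices of $\Gamma_\rho$ lie on seven levels.

| Level | Vertices |
|---|---|
| $0$ | pairs $(p,e)\in\mathbb R^2\times E$ |
| $k=1,2,3,4$ | classes of lifts $L+E_k(\ell)$, where $L$ is a lift of an affine line $\ell$ |
| $5$ | parallel classes of affine lines |
| $6$ | one vertex $o$ |

Thus level 1 consists of the lifts, and level 4 is identified with the set of affine lines. The edges join:

- a level 0 vertex to each lift containing it;
- $L+E_k(\ell)$ to $L+E_{k+1}(\ell)$, for $k=1,2,3$;
- an affine line to its parallel class;
- each parallel class to $o$.

The even levels form the point set $\mathcal P$, and the odd levels form the line set $\mathcal L$. Every vertex has infinitely many neighbours. The vertices of positive level form a tree rooted at $o$, and any vertex $v$ has level $6-\delta(v,o)$. Translations by $E$ are automorphisms.

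## 3. There are no short cycles

The main geometric fact is that the winding number of a pentagon changes sign across at most one straight line.

**Lemma 1.** *For every closed polygon with at most five vertices, there is a nonzero affine function $\lambda$ with $\lambda W\ge0$ almost everywhere.*

*Proof.* Repeating vertices, we may assume there are five. It suffices to treat pentagons with no three vertices collinear. The general case follows by approximation, taking a convergent subsequence of normalized functions $\lambda$.

If the pentagon is simple, take $\lambda=\pm1$. Otherwise, label it so that $p_2p_3$ crosses $p_5p_1$. Choose affine coordinates $(x_1,x_2)$ with
$$p_1=(0,\beta),\quad p_2=(\alpha,0),\quad p_3=(-1,0),\quad p_4=(\xi,\eta),\quad p_5=(0,-1),$$
where $\alpha,\beta>0$ and $\xi\eta\ne0$. Let $A,D_1,D_2$ be the solid triangles $0p_1p_2$, $0p_3p_4$, $0p_4p_5$. Up to an irrelevant overall sign,
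$$W=-1_A-\operatorname{sgn}(\eta)\,1_{D_1}-\operatorname{sgn}(\xi)\,1_{D_2}.$$

If $\xi,\eta>0$, take $\lambda=-1$. If $\xi,\eta<0$, take $\lambda=-x_1$.

Suppose $\xi>0>\eta$. The segment $p_3p_4$ meets the second axis at $(0,-t)$ with $t>0$. If $t\le1$, then $D_1\cap\{x_1\ge0\}\subset D_2$, and $\lambda=-x_1$ works. If $t\ge1$, then $D_2\subset D_1\subset\{x_2\le0\}$, and $\lambda=-x_2$ works.

The case $\eta>0>\xi$ follows by exchanging the coordinates. ∎

A *bow tie* is a closed quadrilateral with no three vertices collinear and with two sides crossing at a point $z$. Its winding function is $\varepsilon(1_A-1_{A'})$, where $\varepsilon=\pm1$ and the triangles $A,A'$ lie in opposite angles at $z$.

**Lemma 2.** *If $M$ has mass zero for a bow tie, then $M=\varepsilon(0,u)$, where $u$ is a strictly positive combination of the two edge vectors of $A$ starting at $z$. In particular, $u$ is nonzero and is parallel to no side of the bow tie.*

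*Proof.* The two triangles have the same $\rho$-mass $m>0$. Their $\rho$-centroids $b,b'$ are interior points, and $u=m\big((b-z)+(z-b')\big)$. Both summands lie in the stated open cone. In the basis formed by the two edge vectors, two sides are parallel to the axes and the other two have negative slope. ∎

**Proposition 3.** *$\Gamma_\rho$ has no cycle of length less than 12.*

*Proof.* Suppose there is one. It must meet level 0, say in the vertices $x_i=(p_i,e_i)$, $1\le i\le n$, in cyclic order. From $x_i$ to $x_{i+1}$ it climbs the tree to some level $k_i$ and then descends. Hence $\sum k_i\le5$.

Distinct lifts through one point lie over distinct intersecting affine lines. So $n=1$ would force $k_1=6$. Therefore $n\ge2$ and all $k_i\le4$.

The $i$th part of the cycle therefore lies over a single affine line $\ell_i$, and $\ell_{i-1}\cap\ell_i=\{p_i\}$. Moreover,
$$e_{i+1}=e_i+T(p_i,p_{i+1})+c_i,\qquad c_i\in E_{k_i}(\ell_i).$$
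If $k_i=1$, then $p_i\neq p_{i+1}$. If $k_i\ge2$, then $c_i\ne0$. Summing around the cycle gives
$$M(p_1,\dots,p_n)+\sum c_i=0. \tag{1}$$

*Case $n=2$.* Here $p_1=p_2$, so we may assume $k_1=2$ and $k_2\in\{2,3\}$. Then $0\ne c_1=-c_2\in E_2(\ell_1)\cap E_3(\ell_2)$. This intersection is zero because the two affine lines are not parallel.

*Case $n=3$.* If the $\ell_i$ were concurrent, all $k_i$ would be at least 2, which is impossible. So they bound a triangle, and $M$ is a nonzero multiple of $\hat b$ for an interior point $b$. If all $k_i\le2$, taking masses in (1) gives a contradiction. Otherwise we may assume $(k_1,k_2,k_3)=(3,1,1)$. Then (1) gives $b\in\ell_1$, again a contradiction.

*Case $n\in\{4,5\}$ with all $k_i=1$.* Any two nonadjacent sides are joined by a third side. If they lay on one affine line, that third side would too, contradicting $\ell_{i-1}\neq\ell_i$. Thus all $\ell_i$ are distinct. So $W$ jumps across each side and is nonzero on some open set. Lemma 1 now gives $\lambda(M)=\int\lambda W\rho>0$, contradicting (1).

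*Case $n=4$ with $(k_1,\dots,k_4)=(2,1,1,1)$.* By (1), $M\in E_2(\ell_1)$, so $M$ has mass zero. If $p_1=p_2$, the polygon is a nondegenerate triangle, whose mass is nonzero. Otherwise no three vertices are collinear. Mass zero excludes a simple quadrilateral, so the polygon is a bow tie. Now $M\in E_2(\ell_1)$ contradicts Lemma 2.

Up to relabelling, these are all the cases. ∎

## 4. A compact topology on the points

### 4.1. The quadric and the cross product

Write vectors of $\mathbb R^7$ as $X=(s,q,a,w,\kappa)$, with $q,w\in\mathbb R^2$, and put
$$Q(X)=s\kappa-[w,q]+2a^2.$$
Let $K$ be the compact space of nonzero vectors with $Q=0$ and $s\ge0$, modulo **positive** scalars. It is the disjoint union of
$$K_0=\{s>0\},\qquad K_2=\{s=0,\ q\ne0\},\qquad K_4=\{s=0,\ q=0\}.$$
On $K_4$ we also have $a=0$.

For $e=(a,u)\in E$, set
$$\sigma(p,e)=\big(1,\ p,\ a,\ 3u-ap,\ 3[u,p]-2a^2\big).$$
This is a homeomorphism from $\mathbb R^2\times E$ onto $K_0$. Translation by $c=(b,v)\in E$ extends to the linear map
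$$\tau_cX=\big(s,\ q,\ a+bs,\ w+3sv-bq,\ \kappa+3[v,q]-4ab-2b^2s\big).$$
These maps give a continuous action of $E$ on $K$ that **fixes $K_4$ pointwise**.

We write $X\times X'=0$ for the following system of alternating bilinear equations:
$$\begin{aligned}
2(sa'-s'a)&=[q,q'], &&\text{(C1)}\\
sw'-s'w&=a'q-aq', &&\text{(C2)}\\
s\kappa'-s'\kappa&=[w,q']-[w',q], &&\text{(C3)}\\
\kappa q'-\kappa'q&=2(aw'-a'w), &&\text{(C4)}\\
\kappa a'-\kappa'a&=[w,w']. &&\text{(C5)}
\end{aligned}$$
Section 5.3 identifies this system with the vanishing of the split octonion cross product. Until then we use only the equations.

For $\rho=1$, the map $T$ is
$$T_1(p,q)=\tfrac12[p,q]\,\big(1,\tfrac13(p+q)\big).$$
For $d\in\mathbb R^2$ and $e=(a,u)$, put $h=\frac12[p,d]$ and
$$R(p,e,d)=\big(0,\ d,\ h,\ hp-ad,\ 3[u,d]-4ah\big).$$
Direct substitution gives
$$\sigma\big(p+td,\ e+T_1(p,p+td)\big)=\sigma(p,e)+tR(p,e,d), \tag{2}$$
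$$\sigma(p,e)\times R(p,e,d)=0. \tag{3}$$
To check (C4) in (3), use the identity $[u,p]d+[p,d]u+[d,u]p=0$.

We normalize elements of $K_2$ by $|q|=1$. For an affine line $\ell$ with unit direction vector $d$, let $K(\ell,d)$ be the set of $X\in K_2$ with
$$q=d,\qquad \ell=\{x:[x,d]=2a\}.$$
These sets partition $K_2$.

On $K(\ell,d)$, the coordinate $a$ is fixed, $w$ is subject only to $[w,d]=2a^2$, and $\kappa$ is free. The formula for $\tau_c$ shows that $E$ acts transitively on $K(\ell,d)$, with stabilizer $E_2(\ell)$. An element $(b,v)\in E_3(\ell)$ satisfies $[v,d]=2ab$, so it acts by
$$X\mapsto X+b\,(0,0,0,-d,2a). \tag{4}$$
For $X,X'\in K(\ell,d)$, we therefore have
$$X\times X'=0\iff X\text{ and }X'\text{ lie in the same }E_3(\ell)\text{-orbit}. \tag{5}$$
Indeed, write $w'=w-bd$. Then (C1)–(C3) hold automatically, (C4) says $\kappa'=\kappa+2ab$, and (C5) follows from this.

### 4.2. Regluing the boundary

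Put $B=T-T_1$. This is the signed integral of the integrable function $\hat x(\rho-1)$ over the triangle $0pq$. Hence $B$ is bounded. It is also additive on collinear triples.

For a unit vector $d$, write $q_n\to\infty d$ if $|q_n|\to\infty$ and $q_n/|q_n|\to d$. Define
$$\beta(p,d)=\operatorname{sgn}[p,d]\int_{[0,1]p+[0,\infty)d}\hat x\,(\rho(x)-1)\,dx .$$
Dominated convergence shows that $\beta$ is bounded and continuous, and that
$$p_n\to p,\quad q_n\to\infty d\quad\Longrightarrow\quad B(p_n,q_n)\to\beta(p,d), \tag{6}$$
$$p_n\to\infty d,\quad q_n\to\infty d\quad\Longrightarrow\quad B(p_n,q_n)\to0. \tag{7}$$
In (6), the signed indicators of the triangles converge almost everywhere to that of the half-strip. In (7), the triangles lie in sectors shrinking to a ray.

Let $L$ be a lift of $\ell$ through $(p,e)$. By (2) and (6), the curve $\sigma(L)$ has, in direction $d$, the endpoint
$$\epsilon(L,d)=\tau_{\beta(p,d)}R(p,e,d)\in K(\ell,d). \tag{8}$$
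The map $L\mapsto\epsilon(L,d)$ is $E$-equivariant. It therefore induces a bijection from the level 2 points over $\ell$ onto $K(\ell,d)$.

Define a surjection $\pi:K\to\mathcal P$ by
$$\pi\sigma(p,e)=(p,e),\qquad \pi\epsilon(L,d)=L+E_2(\ell),$$
$$\pi(0,0,0,w,\kappa)=\begin{cases}\text{the affine line }\{x:[w,x]=\kappa\},&w\ne0,\\ o,&w=0.\end{cases}$$
Give $\mathcal P$ the quotient topology.

**Lemma 4.** *$\mathcal P$ is compact, metrizable and connected. The level 0 points are dense.*

*Proof.* For $p\in\ell$, put
$$J(\ell,d)=\beta(p,-d)-\beta(p,d).$$
By additivity of $B$ along $\ell$, this is independent of $p$. It is a bounded continuous function of the oriented affine line. Equation (8) gives $\epsilon(L,-d)=-\tau_{J(\ell,d)}\epsilon(L,d)$.

Thus the fibres of $\pi$ are the single points of $K_0$ and the orbits of the following involution of $K_2\cup K_4$:
$$\iota X=-\tau_{J(\ell,d)}X\quad\text{on }K(\ell,d),\qquad \iota X=-X\quad\text{on }K_4.$$
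This map is continuous at points of $K_2$. It is also continuous at points of $K_4$, because $J$ is bounded and $E$ fixes $K_4$ pointwise. The equivalence relation is therefore closed in $K\times K$, and the quotient is compact and metrizable.

By (8), the level 2 point of a lift is a limit of its level 0 points. Letting $b\to\infty$ in (4) shows that the level 4 point of a level 3 line is a limit of its level 2 points. Finally, $o$ is a limit of level 4 points. So the connected set $\pi(K_0)$ is dense. ∎

### 4.3. Collinearity is closed

For points $x,y$, write $x\sim y$ if $\delta(x,y)\le2$.

**Lemma 5.** *If $X\in K$, $X'\in K_4$ and $X\times X'=0$, then $\pi(\tau_cX)\sim\pi X'$ for every $c\in E$.*

*Proof.* If $s>0$, then (C2) and (C3) give $X'=0$, which is impossible.

If $X\in K(\ell,d)$, then (C3) and (C4) give $(w',\kappa')=t(d,-2a)$ for some $t\neq0$. Hence $\pi X'=\ell$, which is collinear with every level 2 point over $\ell$.

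If $X\in K_4$, the system reduces to $[w,w']=0$. This says exactly that $\pi X$ and $\pi X'$ lie on a common level 5 line. ∎

**Proposition 6.** *The relation $\sim$ is closed in $\mathcal P\times\mathcal P$.*

*Proof.* Let $S\subset K\times K$ consist of the following pairs:

- (i) pairs in $\sigma(L)$, for some lift $L$;
- (ii) pairs in one $E_3(\ell)$-orbit in some $K(\ell,d)$;
- (iii) pairs in $K_4$ with $[w,w']=0$.

By the last paragraph of the proof of Lemma 4, every collinear pair is a limit of images of pairs in $S$. Since $K$ is compact, it suffices to prove that $\pi X\sim\pi X'$ whenever $(X,X')$ is a limit of pairs $(X_n,X_n')\in S$. We may assume that all these pairs have the same type.

For types (ii) and (iii), we have $X\times X'=0$. If either limit lies in $K_4$, apply Lemma 5. Otherwise both lie in the same $K(\ell,d)$, and (5) applies.

For type (i), write
$$X_n=\sigma(p_n,e_n),\qquad X_n'=\sigma\big(p_n',\ e_n+T(p_n,p_n')\big).$$
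Pass to a subsequence with $B(p_n,p_n')\to c$. By (2) and (3), $X_n\times\tau_{-B(p_n,p_n')}X_n'=0$. Hence
$$X\times\tau_{-c}X'=0. \tag{9}$$
If either limit lies in $K_4$, Lemma 5 finishes the proof. If both lie in $K_0$, continuity of $T$ does so. Up to exchanging the two sequences, two cases remain.

*Case 1: $X=\sigma(p,e)$ and $X'\in K_2$, with $q'=d$.* By (6), $c=\beta(p,d)$. Equations (C1)–(C3) determine $\tau_{-c}X'$ from $X$ and $d$, so (3) gives $\tau_{-c}X'=R(p,e,d)$. By (8), $X'$ is an endpoint of a lift through $(p,e)$. Thus $\pi X\sim\pi X'$.

*Case 2: $X\in K(\ell,d)$ and $X'\in K_2$.* Equations (C1) and (C2) give $X'\in K(\ell,\pm d)$. With the plus sign, (7) gives $c=0$, and (5) applies.

Suppose the sign is minus, so that $p_n\to\infty d$ and $p_n'\to\infty(-d)$. Write $\ell=\{x:[x,d]=2a\}$. Let $a_n,a_n'$ be the masses of $e_n$ and $e_n+T(p_n,p_n')$. Convergence in $K$ gives $a_n/|p_n|\to a$ and $a_n'/|p_n'|\to-a$. Since $B$ is bounded,
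$$a_n-a_n'=\tfrac12[p_n',p_n]+O(1).$$
With $N_n=|p_n|+|p_n'|$, it follows that
$$\frac{p_n-p_n'}{N_n}\to d,\qquad \frac{[p_n',p_n]}{N_n}\to2a.$$
The affine line $p_np_n'$ has equation $[x,p_n-p_n']=[p_n',p_n]$, so it converges to $\ell$. Choose points $r_n$ on these lines converging to some $r\in\ell$. By (6),
$$B(p_n,p_n')=B(r_n,p_n')-B(r_n,p_n)\to J(\ell,d).$$
Thus $-c=J(\ell,-d)$, and (9) says $X\times\iota X'=0$. Both $X$ and $\iota X'$ lie in $K(\ell,d)$. By (5), $\pi X\sim\pi\iota X'=\pi X'$. ∎

**Corollary 7.** *The relation $\delta\le4$ on $\mathcal P$ is closed. For each line $\Lambda$, the set of points on $\Lambda$ and the set $\{x\in\mathcal P:\delta(x,\Lambda)\le5\}$ are closed.*

*Proof.* On a compact Hausdorff space, a composition of closed relations is closed, and a closed relation carries closed sets to closed sets. By Proposition 3, the points on $\Lambda$ are exactly those collinear with two given distinct points of $\Lambda$. All three assertions follow. ∎

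## 5. The graph is a compact connected hexagon

### 5.1. The diameter

**Proposition 8.** *For every point $x$ and line $\Lambda$, we have $\delta(x,\Lambda)\le5$.*

*Proof.* Fix $\Lambda$. By Corollary 7, it suffices to treat a dense set of points. If $\Lambda$ has level 5, every level 0 point is at distance 5 from it, and we are done.

Otherwise $\Lambda$ is $L$ or $L+E_3(\ell)$, where $L$ is the graph of a function $f$ on $\ell$. It suffices to treat $x=(p,e)$ with $p\notin\ell$. Fix such a $p$. For $q\in\ell$, put
$$F(q)=f(q)+T(q,p).$$
Then $(p,F(q))\sim(q,f(q))$, and
$$F(q)-F(q_0)=M(q_0,q,p).$$
The right side has nonzero mass for $q\ne q_0$. It differs by a bounded amount from its value for $\rho=1$, which is the signed area of the triangle times $\big(1,\frac13(q_0+q+p)\big)$. By the intermediate value theorem:

- the mass of $F$ is a bijection $\ell\to\mathbb R$;
- if $\lambda$ is an affine function with zero set $\ell$, then $\lambda\circ F$ maps $\ell$ onto $\mathbb R$.

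Suppose $\Lambda=L+E_3(\ell)$. Choose $q$ so that $c=e-F(q)$ lies in $\ker\lambda=E_3(\ell)$. Then $x$ is collinear with $(q,f(q)+c)$, which is at distance 3 from $\Lambda$.

It remains to treat $\Lambda=L$. Define
$$\Omega=\{(q,r)\in\ell\times\mathbb R^2:\ r\notin\ell,\ \ p,q,r\text{ not collinear}\},$$
$$H(q,r)=f(q)+T(q,r)+T(r,p).$$
We claim that $\delta((p,e),L)\le5$ exactly when one of the following holds:

- (a) for some $q\in\ell$, the vector $e-F(q)$ lies in $E_2(\ell)\cup E_2(pq)$;
- (b) $e\in H(\Omega)$.

Distance 1 is impossible, and distance 3 means $e=F(q)$ for some $q$. In a path $(x,L_1,y,L_2,y',L)$ of length 5, the points $y,y'$ have level 0 or 2. They cannot both have level 2, since then $L_1$ would lie over $\ell$. If only $y$ has level 2, we get (a) with $E_2(pq)$. If only $y'$ has level 2, we get (a) with $E_2(\ell)$. If both have level 0, lying over $r$ and $q$ respectively, we get (b). Conversely, each condition yields such a path or a shorter one. This proves the claim.

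Distinct elements of $\Omega$ give distinct paths of length 5 ending at $L$. By Proposition 3, $H$ is injective on $\Omega$. Since $\Omega$ and $E$ are 3-manifolds, invariance of domain shows that **$H(\Omega)$ is open**.

Let $E^0$ be the plane of vectors of mass zero. Fix $q_0\in\ell$ and put
$$U=\{c\in E^0:\ \delta((p,F(q_0)+c),L)\le5\}.$$
As the mass of $F$ is surjective, it suffices to show that $U=E^0$.

The set $U$ is closed by Corollary 7. It contains the two axes $E_2(\ell)$ and $E_2(pq_0)$. Because the mass of $F$ is injective, condition (a) contributes only these axes. Off the axes, $U$ therefore agrees with the open set $E^0\cap(H(\Omega)-F(q_0))$. So $U$ is open and closed in each of the four open quadrants. We need only show that it meets each quadrant.

We have
$$H(q,r)-F(q_0)=M(q_0,q,r,p). \tag{10}$$
Choose positively oriented affine coordinates in which $q_0=0$, $p=(0,1)$, and $\ell$ is the first axis. For $\varepsilon=\pm1$ and $t>0$, consider the following bow ties $(q_0,q,r,p)$, with crossing point $z$. In each case $(q,r)\in\Omega$.

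| $q$ | $z$ | $r$ | fixed triangle $A$ | other triangle $A'$ |
|---|---|---|---|---|
| $(\varepsilon,0)$ | $(0,\frac12)$ | $z+t(z-q)$ | $q_0qz$ | $zrp$ |
| $(2\varepsilon,0)$ | $(\varepsilon,0)$ | $z+t(z-p)$ | $q_0zp$ | $zqr$ |

In both rows, $W=\varepsilon(1_A-1_{A'})$. The mass of $A'$ increases continuously from 0 to $\infty$ with $t$. Choose $t$ so that it equals the mass of $A$. Then the vector (10) belongs to $U$. By Lemma 2, its coordinates have signs $(+,-\varepsilon)$ in the first row and $(-,\varepsilon)$ in the second. All four quadrants occur. ∎

Proposition 8 shows that the diameter is at most 6. By Proposition 3, a path of length 6 has endpoints at distance 6. A graph of diameter 6 without leaves contains a cycle of length at most 13, and here all cycles are even. So the girth is 12, and $\Gamma_\rho$ is a generalized hexagon.

### 5.2. The topology on the lines

Identify each line with its compact set of points, and give $\mathcal L$ the Hausdorff metric.

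*Compactness.* The nonempty compact subsets of $\mathcal P$ form a compact space. So it suffices to show that a Hausdorff limit $C$ of lines $\Lambda_n$ is a line.

By Proposition 6, the points of $C$ are pairwise collinear. There are no triangles, so $C$ lies in a line $\Lambda$. Let $y\in\Lambda$. Extend $(\Lambda,y)$ to a path of length 5, ending at a point $x$. Then $y$ is the only point of $\Lambda$ within distance 4 of $x$. By Proposition 8, there are points $y_n\in\Lambda_n$ with $\delta(x,y_n)\le4$. Any accumulation point of the $y_n$ lies in $C$, and equals $y$ by Corollary 7. Hence $C=\Lambda$.

*Continuity.* Incidence is closed by the definition of the Hausdorff metric. Consider the map sending a pair at distance 5 to the path joining it. A limit of such paths is a walk of length 5. If its endpoints are at distance 5, it is their unique shortest path. So the map has closed graph and takes values in a compact space. It is therefore continuous.

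*Circles and connectedness.* The subspace $\pi(K_4)$ is a real projective plane, and the level 5 lines are its projective lines through $o$. So the neighbours of $o$ form a circle, as do the neighbours of any level 5 line.

In a generalized hexagon, any two vertices of the same type have a common opposite, that is, a vertex at distance 6 from both [7, Lemma 1.5.1]. Paths of length 5 give a bijection between the neighbour sets of opposite vertices, and we have just shown that it is a homeomorphism. Thus every neighbour set is a circle.

The compact space of incident pairs maps onto the connected space $\mathcal P$ with connected fibres. So it is connected, and so is its image $\mathcal L$. This proves part 1 of the Theorem.

### 5.3. The constant density

Equations (C1)–(C5) say that $\varphi(X,X',\cdot)=0$, where
$$\varphi=2\,da\wedge(d\kappa\wedge ds+dw_1\wedge dq_2-dw_2\wedge dq_1)+2\,ds\wedge dw_1\wedge dw_2-d\kappa\wedge dq_1\wedge dq_2 .$$
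After rescaling coordinates, this is the standard split $G_2$ form
$$e^0\wedge\sum_{i=1}^3 e^i\wedge f^i+e^1\wedge e^2\wedge e^3+f^1\wedge f^2\wedge f^3.$$
Up to such rescaling, it is the form $(x\times y)\cdot z$ in a null triple basis of [2].

If $\rho=1$, then $\iota=-1$, so $\mathcal P$ is the projective quadric $Q=0$. By (2)–(5) and the description of $K_4$, every line of $\Gamma_1$ is a projective line on which the cross product vanishes. Only null vectors have zero cross product with an independent vector, so $Q=0$ is the octonionic null quadric.

Thus $\Gamma_1$ is a subgraph of the real split Cayley hexagon containing all its points. Any further line would create a cycle of length at most 8. So the two hexagons coincide.

## 6. Isomorphisms and the Moufang condition

**Lemma 9.** *An isomorphism $\Gamma_\rho\to\Gamma_{\rho'}$ taking $o$ to $o$ induces an invertible affine map $g$ of the plane with $\rho'\circ g=\rho$. Every such $g$ occurs. If $g$ is the identity, the isomorphism is a translation by an element of $E$.*

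*Proof.* Primes refer to $\rho'$. First suppose $\rho'\circ g=\rho$. Define $G\in GL(E)$ by $G\hat x=\det(g)\,\widehat{gx}$. Change of variables gives
$$GT(p,q)=M'(g0,gp,gq)=T'(g0,gp)+T'(gp,gq)-T'(g0,gq).$$
Hence the map
$$(p,e)\mapsto\big(gp,\ Ge+T'(g0,gp)\big)$$
takes lifts to lifts. Since $GE_k(\ell)=E_k(g\ell)$, it extends to an isomorphism inducing $g$.

Now let $\theta$ be any isomorphism taking $o$ to $o$. It preserves levels, so it permutes the affine lines. The affine lines at distance 4 from $(p,e)$ are exactly those through $p$. Thus $\theta$ induces a collineation $g$ of the real affine plane, which is an affine map. Using the first paragraph to replace $\rho$ by $\rho\circ g^{-1}$, we may assume that $g$ is the identity.

Write $\theta(p,e)=(p,\phi_p(e))$. Preservation of collinearity gives
$$\phi_q(e+T(p,q))=\phi_p(e)+T'(p,q).$$
Taking $p=0$ shows that all $\phi_q$ equal one map $\phi$. After composing with a translation, we may assume $\phi(0)=0$. Then
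$$\phi(T(p,q))=T'(p,q),\qquad \phi(e+T(p,q))=\phi(e)+\phi(T(p,q)).$$
By (10), the subgroup generated by the values of $T$ contains a nonempty open set, so it is all of $E$. Hence $\phi$ is additive.

Since $\theta$ preserves the level 3 classes over each $\ell$, the map $\phi$ preserves every $E_3(\ell)$. Every one-dimensional subspace of $E$ is the intersection of two such planes. So $\phi(e)=t_ee$ for each $e\neq0$, and additivity on independent vectors forces $t_e$ to be a constant $t$.

Therefore $T'=tT$, and $\rho'$ and $t\rho$ have the same integral over every triangle. It follows that $\rho'=t\rho$. Admissibility forces $t=1$. The normalized $\theta$ thus fixes every level 0 vertex, and hence every vertex. ∎

**Lemma 10.** *If $\rho\ne1$, then $\operatorname{Sym}(\rho)$ is conjugate in the affine group to a subgroup of $O(2)$.*

*Proof.* The measure $\nu=|\rho-1|\,dx$ is nonzero, with finite mass and finite first moment. If $\rho\circ g=\rho$, comparing total masses gives $|\det g|=1$, so $g$ preserves $\nu$. It therefore fixes the barycentre $b$ of $\nu$. Its linear part preserves the norm
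$$\xi\mapsto\int|\xi(x-b)|\,d\nu(x)$$
on the dual plane. The isometry group of a norm is compact, so it preserves an inner product. ∎

Call a point $x$ of a hexagon *stiff* if, for each line $\Lambda$ through $x$, the group of automorphisms fixing $x$ and $\Lambda$ has only finite orbits on the lines through $x$. Isomorphisms preserve stiffness.

**Proof of part 2.** The case $\rho=1$ was treated in Section 5.3. Let $\rho\ne1$. The lines through $o$ are the directions of the plane. By Lemmas 9 and 10, the stabilizer of $o$ acts on them through a group conjugate to a subgroup of $O(2)$. The stabilizer of a direction in $O(2)$ has order 4, so $o$ is stiff.

In a Moufang hexagon, the stabilizer of an incident pair $(x,\Lambda)$ is transitive on the other lines through $x$. There are infinitely many lines through $o$. Hence $\Gamma_\rho$ is not Moufang. ∎

**Proof of parts 3 and 4.** For any admissible density, no point of level 2 or 4 is stiff:

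- The group $E$ fixes a level 4 point $\ell$ and its parallel class. It is transitive on the level 3 lines through $\ell$.
- The group $E_2(\ell)$ fixes a level 2 point over $\ell$ and the level 3 line through it. It is transitive on the lifts through that point.

Let $\theta:\Gamma_\rho\to\Gamma_{\rho'}$ be an isomorphism, with $\rho\neq1$. The point $x=\theta(o)$ is stiff, so it is $o$ or has level 0.

Suppose it has level 0, and choose $c\ne0$ of mass zero. The translate $x+c$ is also stiff. Let $L$ be the lift through $x$ of the affine line $\ell$ with $c\in E_2(\ell)$. The path
$$x,\quad L,\quad L+E_2(\ell),\quad L+c,\quad x+c$$
shows that $\delta(x,x+c)=4$. Then $\theta^{-1}(x+c)$ is a stiff point of level 2 in $\Gamma_\rho$, a contradiction.

Thus $\theta(o)=o$. If instead $\rho'\neq1$, the same argument applies to $\theta^{-1}$. The case $\rho=\rho'=1$ of part 3 is trivial. Parts 3 and 4 now follow from Lemmas 9 and 10. ∎

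## References

1. A. A. Agrachev, Rolling balls and octonions, *Proc. Steklov Inst. Math.* 258 (2007), 13–22.
2. J. C. Baez and J. Huerta, $G_2$ and the rolling ball, *Trans. Amer. Math. Soc.* 366 (2014), 5257–5293; arXiv:1205.2447.
3. D. Ferus, H. Karcher and H. F. Münzner, Cliffordalgebren und neue isoparametrische Hyperflächen, *Math. Z.* 177 (1981).
4. T. Grundhöfer, N. Knarr and L. Kramer, Flag-homogeneous compact connected polygons, *Geom. Dedicata* 55 (1995), 95–114.
5. T. Grundhöfer and H. Van Maldeghem, Topological polygons and affine buildings of rank three, *Atti Sem. Mat. Fis. Univ. Modena* 38 (1990).
6. N. Knarr, The nonexistence of certain topological polygons, *Forum Math.* 2 (1990), 603–612.
7. L. Kramer, *Compact Polygons*, dissertation, Tübingen, 1994; arXiv:math/0104064.
8. F. R. Moulton, A simple non-Desarguesian plane geometry, *Trans. Amer. Math. Soc.* 3 (1902), 192–195.
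9. Yu. L. Sachkov, Exponential map in the generalized Dido problem, *Sb. Math.* 194 (2003).
10. K. Tent, Very homogeneous generalized $n$-gons of finite Morley rank, *J. London Math. Soc.* 62 (2000).
11. G. Thorbergsson, Clifford algebras and polar planes, *Duke Math. J.* 67 (1992).
12. J. Tits, Sur la trialité et certains groupes qui s'en déduisent, *Publ. Math. IHÉS* 2 (1959).
13. H. Van Maldeghem, *Generalized Polygons*, Birkhäuser, 1998.
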